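\documentclass[10pt]{amsart}
\usepackage{amssymb}

\title[A Rigid Dualizing Complex that Is Not Auslander]{Wandering Flops and a Rigid Dualizing Complex that Is Not Auslander}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\em Mathematics Subject Classification} 2020.
Primary: 16E65; Secondary: 14A22, 14E07, 14F08, 16S38.}
\keywords{Dualizing complexes, Auslander condition, Gorenstein algebras, flops.}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{que}[equation]{Question}
\numberwithin{equation}{section}

\newcommand{\opn}{\operatorname}
\newcommand{\mcal}{\mathcal}
\newcommand{\msf}{\mathsf}
\newcommand{\mrm}{\mathrm}
\newcommand{\mbb}{\mathbb}
\newcommand{\OO}{\mathcal{O}}
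\newcommand{\HH}{\mathrm{H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\rmitem}[1]{\item[\textup{(#1)}]}

\begin{document}

\begin{abstract}
We construct a noetherian connected graded domain over $\mbb{C}$ whose rigid dualizing complex is not Auslander. This answers a question of Yekutieli and Zhang. We also obtain a noetherian Artin--Schelter Gorenstein domain that is neither Auslander--Gorenstein nor strongly noetherian. The algebras come from a birational self-map of a rational threefold, namely a discrete Painlev\'e equation, whose iterates flop infinitely many disjoint curves. The main geometric result is that any curve on the threefold meets only finitely many of them.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

In commutative algebra duality is governed by dimension. If $R$ is the normalized dualizing complex of an affine algebra and $M$ is a finite module, then the support of $\opn{Ext}^{-i}(M,R)$ has dimension at most $i$. Dualizing complexes over noncommutative algebras were defined by Yekutieli \cite{Ye}, and Van den Bergh \cite{VdB} singled out a canonical one, the {\em rigid} dualizing complex. Modules no longer have supports in this setting. The bound above is replaced by the {\em Auslander property} (Definition \ref{dfn.dc}), which makes the {\em canonical dimension}
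\[ \opn{Cdim} M := \sup\, \{ i \mid \opn{Ext}^{-i}_A(M,R) \neq 0 \} \]
an exact dimension function. Many ring theoretic applications of duality depend on it.

Rigid dualizing complexes are known to be Auslander for large classes of algebras. Among them are noetherian connected graded algebras that are PI or have enough normal elements \cite{YZ1}, and differential algebras of finite type \cite{YZ2}. In \cite{YZ2} the property is also used to describe perverse modules by support conditions. At the end of the introduction to \cite{YZ1}, Yekutieli and Zhang asked whether a rigid dualizing complex is always Auslander. The goal of this paper is to show that it is not, even for connected graded Gorenstein domains.

Throughout the paper the base field is $\mbb{C}$. Modules are right modules by default, ``finite'' means finitely generated, and ``noetherian'' means noetherian on both sides.

\begin{thm} \label{thm0.1}
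There is a noetherian connected graded domain $A$, generated in degree $1$ and of finite Gelfand--Kirillov dimension, that has a rigid dualizing complex which is not Auslander. Indeed there is an exact sequence $0 \to M' \to M \to M'' \to 0$ of finite graded $A$-modules, where $M''$ has Hilbert series $(1-t)^{-1}$, such that
\[ \opn{Cdim} M' = 3, \qquad \opn{Cdim} M = 1, \qquad \opn{Cdim} M'' = 2 . \]
\end{thm}

For graded modules $\opn{Cdim}$ is the top degree of local cohomology. So Grothendieck's vanishing theorem fails for the module $M''$, which has Gelfand--Kirillov dimension $1$.

Levasseur \cite{Le} proved that a noetherian connected graded Auslander--Gorenstein algebra is Artin--Schelter (AS) Gorenstein. The converse holds for PI algebras \cite{SZ} and for algebras with enough normal elements \cite{Zh}. In general it is false:

\begin{thm} \label{thm0.2}
There is a noetherian connected graded AS-Gorenstein domain $B$, of injective dimension $5$ and finite Gelfand--Kirillov dimension, that is not Auslander--Gorenstein.
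\end{thm}

Recall that an algebra is {\em strongly noetherian} if its tensor product with every commutative noetherian algebra is noetherian.

\begin{thm} \label{thm0.3}
The algebras $A$ and $B$ are not strongly noetherian, and the algebras $A \otimes A$ and $B \otimes B$ are not noetherian.
\end{thm}

The algebra $A$ is defined like a twisted homogeneous coordinate ring, with the automorphism replaced by a birational self-map $\sigma$ of a threefold $X$ that is a composition of Atiyah flops. A flop is a derived equivalence, and this is why $A$ has a dualizing complex. But a flop moves two line bundles on the flopped curve to different cohomological degrees, although one is a subsheaf of the other, and this is why the Auslander property fails.

The difficulty is to make $A$ noetherian. We need the degrees of $\sigma^n$ to grow quadratically and the curves flopped by the iterates to be pairwise disjoint. Above all, no curve on $X$ may meet infinitely many of them. We call such a map a {\em wandering flop} (Definition \ref{dfn.wf}). The key geometric result is:

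\begin{thm} \label{thm0.4}
There is a smooth projective rational threefold with a wandering flop that preserves an effective anticanonical divisor.
\end{thm}

This is restated as Theorem \ref{thm.exist}. The threefold is a pencil of blowups of $\mbb{P}^2$ at nine points of a cuspidal cubic, and the map is the additive discrete Painlev\'e equation of type $E_8^{(1)}$. Theorems \ref{thm0.1}, \ref{thm0.2} and \ref{thm0.3} follow by combining it with Theorems \ref{thm.main}, \ref{thm.gor} and \ref{thm.strong} respectively.

Here is how the construction relates to earlier work. The algebra attached to a correspondence goes back to \cite{ATV}. For automorphisms the noetherian property was established in \cite{AV} and \cite{Ke}, and Keeler identified the role of polynomial degree growth. Our condition on curves is a form of the critical density of \cite{Ro1} and \cite{KRS}, and of the critical transversality of \cite{Si}. The closest earlier example is due to Rogalski and Sierra \cite{RS}, who built a noetherian algebra from a birational self-map of a surface. Noetherian graded algebras that are not strongly noetherian, or that have non-noetherian tensor products, occur in \cite{Ro1}, \cite{Ro2}, \cite{KRS} and \cite{RS}. Those examples fail the condition $\chi$ on at least one side, so they have no balanced dualizing complex.

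The t-structure of Section \ref{sec.t} is of the kind studied by Minamoto \cite{Mi}, and the trivial extension in Section \ref{sec.gor} is taken from J{\o}rgensen \cite{Jo}. The material of Section \ref{sec.crem} is classical; see \cite{DO}, \cite{Sa} and \cite{Bo}. Infinite sequences of flops coming from Cremona transformations were used for other purposes by Lesieutre \cite{Ls}. We do not settle the corresponding questions for AS-regular algebras; see Question \ref{que}.

\section{Review of Graded Duality}

\begin{dfn}[\cite{Ye}, \cite{VdB}, \cite{YZ1}] \label{dfn.dc}
Let $A$ be a noetherian algebra. A bounded complex of $A$-bimodules $R$ is {\em dualizing} if, on each side, it has finite injective dimension and finite cohomologies, and the morphism $A \to \opn{RHom}(R,R)$ is an isomorphism. It is {\em rigid} if moreover $R \cong \opn{RHom}_{A^{\mrm{e}}}(A, R \otimes R)$ in the derived category of bimodules. It is {\em Auslander} if for every finite module $M$ on either side and every submodule $N \subset \opn{Ext}^j(M,R)$ one has $\opn{Ext}^i(N,R) = 0$ for all $i<j$.
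\end{dfn}

A rigid dualizing complex is unique up to isomorphism \cite[Proposition 8.2]{VdB}. If $R$ is Auslander then $\opn{Cdim} M' \leq \opn{Cdim} M$ whenever $M' \subset M$ \cite[Theorem 2.10]{YZ1}. The algebra $A$ is {\em Auslander--Gorenstein} if the bimodule $A$ is an Auslander dualizing complex.

Now let $A$ be connected graded, with augmentation ideal $\m$ and local cohomology functors $\HH^j_{\m} = \mrm{R}^j \Gamma_{\m}$. We write $(-)^*$ for the graded dual. The algebra satisfies $\chi$ if all the spaces $\opn{Ext}^j_A(\mbb{C},M)$ are finite dimensional for finite graded $M$. It is {\em AS-Gorenstein of dimension $d$} if, on each side, $A$ has graded injective dimension $d$ and $\opn{Ext}^j_A(\mbb{C},A)$ is one dimensional for $j=d$ and zero otherwise.

We shall use the following two results.

\begin{thm}[{\cite[Theorems 4.5 and 7.4, Proposition 7.2]{AZ}}] \label{thm.az}
Let $\msf{C}$ be a $\mbb{C}$-linear abelian category with noetherian objects and finite dimensional $\opn{Ext}$ groups. Let $O$ be an object with $\opn{End}(O) = \mbb{C}$ and let $s$ be an autoequivalence. Assume that every $F \in \msf{C}$ is a quotient of a finite sum of objects $s^{-n}O$ with $n>0$, and that $\opn{Ext}^j(O,s^nF) = 0$ for $j>0$ and $n \gg 0$. Put $\Gamma_* F := \bigoplus_{n \geq 0} \opn{Hom}(O,s^nF)$.
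\begin{enumerate}
\item The algebra $A := \Gamma_* O$, with product $ab := s^{\deg b}(a) \circ b$, is right noetherian and satisfies $\chi$.
\item Each $\Gamma_* F$ is a finite $A$-module, and every finite graded $A$-module agrees with one of these in large degrees.
\item One has $\HH^0_{\m}(\Gamma_*F) = 0$, and there are functorial isomorphisms
\[ \HH^1_{\m}(\Gamma_*F) \cong \bigoplus_{n<0} \opn{Hom}(O,s^nF), \qquad
\HH^{j+1}_{\m}(\Gamma_*F) \cong \bigoplus_{n \in \mbb{Z}} \opn{Ext}^j(O,s^nF) \quad (j>0). \]
\end{enumerate}
\end{thm}

\begin{thm}[{\cite[Theorems 5.1 and 6.3, Proposition 8.2]{VdB}}] \label{thm.vdb}
Let $A$ be a noetherian connected graded algebra. Assume that on both sides $\chi$ holds and $\Gamma_{\m}$ has finite cohomological dimension. Then $R_A := (\mrm{R}\Gamma_{\m} A)^*$ is a rigid dualizing complex, and $\opn{Ext}^{-j}_A(M,R_A) \cong \HH^j_{\m}(M)^*$ for finite graded modules $M$ on either side.
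\end{thm}

The complex $R_A$ is also called the {\em balanced} dualizing complex. It remains a rigid dualizing complex when the grading is forgotten; see \cite[Section 6]{YZ1}.

\section{Wandering Flops}

Let $C$ be a smooth rational curve in a smooth threefold, with normal bundle $\OO(-1)^2$. Its blowup has exceptional divisor $C \times C'$, where $C' \cong \mbb{P}^1$, and the normal bundle of this divisor is $\OO(-1,-1)$. Contracting the divisor onto $C'$ is the {\em Atiyah flop} of $C$.

\begin{dfn} \label{dfn.wf}
Let $X$ be a smooth projective threefold. A birational map $\sigma : X \dashrightarrow X$ is a {\em wandering flop} if there are pairwise disjoint nonempty closed subsets $C_i \subset X$, $i \in \mbb{Z}$, each a finite disjoint union of smooth rational curves with normal bundle $\OO(-1)^2$, such that:
\begin{enumerate}
\rmitem{i} The map $\sigma$ is the composition of the Atiyah flops of the components of $C_0$, taken one at a time through smooth projective threefolds, and an isomorphism with $X$. The flopped curves are the components of $C_{-1}$. Thus $\sigma = q \circ p^{-1}$, where $p, q : X_1 \to X$ are the blowups of $C_0$ and $C_{-1}$, with common exceptional divisor $G$.
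\rmitem{ii} $\sigma(C_i) = C_{i-1}$ for all $i \neq 0$.
\rmitem{iii} For every divisor $M$ on $X$, the divisor $\eta := \sigma^*M - 2M + \sigma_*M$ has numerically equivalent pullbacks $p^*\eta$ and $q^*\eta$.
\rmitem{iv} Every curve in $X$ meets only finitely many of the $C_i$.
\end{enumerate}
\end{dfn}

The inverse of a wandering flop is again one. Condition (iv) implies that a proper closed subset of $X$ contains components of only finitely many $C_i$, because a hyperplane section of a surface meets every curve on that surface.

From here until the end of Section \ref{sec.gor} we fix a wandering flop $\sigma$. View $X_1$ as a closed subvariety of $X \times X$ by means of $(p,q)$. For $n \geq 0$ let
\[ X_n := \{ (x_0,\ldots,x_n) \in X^{n+1} \mid (x_j,x_{j+1}) \in X_1 \text{ for all } j \} \]
be the iterated fiber product, with projections $\pi_0,\ldots,\pi_n$ to $X$. Since the $C_i$ are disjoint, induction shows that $\pi_i$ is the blowup of $C_{-i} \cup \cdots \cup C_{n-1-i}$. So $X_n$ is a smooth projective threefold. All the $\pi_i$ have the same exceptional divisor $G_0 + \cdots + G_{n-1}$, where $G_j$ is the pullback of $G$ by $(\pi_j,\pi_{j+1})$. The $G_j$ are disjoint. The class $K := \pi_i^* K_X = K_{X_n} - \sum_j G_j$ does not depend on $i$.

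Fix a very ample divisor $L$ on $X$ such that
\begin{equation} \label{eqn.L}
\tfrac14 L - K_X \quad \text{and} \quad \tfrac14 (p^*L + q^*L) - G \quad \text{are nef.}
\end{equation}
Any large multiple of an ample divisor will do. On $X_n$ put $L_i := \pi_i^*L$ and $\mcal{L}_n := L_0 + \cdots + L_n$. The divisor $\mcal{L}_n$ is very ample.

\begin{dfn}
The graded algebra $A = A(X,\sigma,L)$ has components $A_0 := \mbb{C}$ and $A_{n+1} := \HH^0(X_n,\OO(\mcal{L}_n))$. The product of $a \in A_m$ and $b \in A_n$ is
\[ (ab)(x_0,\ldots,x_{m+n-1}) := a(x_0,\ldots,x_{m-1})\, b(x_m,\ldots,x_{m+n-1}) . \]
\end{dfn}

The algebra $A$ is a domain because each $X_n$ is integral. Reversing the coordinates gives $A^{\mrm{op}} \cong A(X,\sigma^{-1},L)$.

\begin{lem} \label{lem.kod}
Let $M$ be a divisor on $X_n$ such that $\frac14 \mcal{L}_n + M - K$ is nef. Then $\HH^j(X_n,\OO(\mcal{L}_n+M)) = 0$ and $\mrm{R}^j\pi_{n*}\OO(\mcal{L}_n+M) = 0$ for all $j>0$. This applies in particular to $M=0$ and $M=K$.
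\end{lem}

\begin{proof}
By (\ref{eqn.L}) the divisor $\frac12\mcal{L}_n - \sum_j G_j$ is nef. Hence $\mcal{L}_n + M - K_{X_n}$ is the sum of $\frac14\mcal{L}_n$ and two nef divisors, so it is ample. By Kodaira vanishing $\mcal{L}_n + M + kL_n$ has no higher cohomology for any $k \geq 0$. Take $k=0$ for the first assertion and $k \gg 0$ for the second.
\end{proof}

\begin{lem} \label{lem.growth}
For every integer $m>0$ there is an integer $r = r(m)$ with the following property. If $n \geq r$ and $\Gamma \subset X_n$ is an irreducible curve not contained in $G_0 \cup \cdots \cup G_{r-1}$, then $\mcal{L}_n \cdot \Gamma \geq m\, L_0 \cdot \Gamma$.
\end{lem}

\begin{proof}
Let $\eta := \sigma^*L - 2L + \sigma_*L$, and choose an integer $c \geq 1$ such that $cL-\eta$ is nef. Put $l := 4m$ and $r := cl^3$. By projecting to $X_r$ we may assume that $n=r$.

Let $h_i := L_i \cdot \Gamma \geq 0$, let $S := \sum_{i=0}^r h_i$, and let $\kappa := \max\{0, \pi_i^*\eta \cdot \Gamma\}$. By condition (iii), $\kappa$ is independent of $i$. Since $\kappa \leq c h_i$ for all $i$, we get $\kappa l^3 \leq S$.

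The divisors $p^*\sigma^*L - q^*L$ and $q^*\sigma_*L - p^*L$ are supported on $G$, and intersecting with the rulings shows that they are effective. Therefore $h_{i-1} - 2h_i + h_{i+1} \leq \kappa$ for $0<i<r$. So $h_i - \kappa i^2/2$ is a concave function of $i$, and as $h_l \geq 0$ we obtain
\[ h_i \geq (1 - i/l)\, h_0 - \kappa\, i(l-i)/2 \qquad (0 \leq i \leq l) . \]
Summing over $i$ gives $l h_0/2 \leq S + \kappa l^3 \leq 2S$. Hence $S \geq m h_0$.
\end{proof}

\begin{lem} \label{lem.nef}
For every $m>0$ there is an effective divisor $\Delta = a(G_0 + \cdots + G_{r-1})$ such that $\frac14\mcal{L}_n - mL_0 - \Delta$ is nef on $X_n$ for all $n \gg 0$.
\end{lem}

\begin{proof}
Let $r := r(4m)$, and choose $a$ with $a \geq m\, L \cdot C$ for every component $C$ of $C_0 \cup \cdots \cup C_{r-1}$. Since $\pi_0$ is a blowup, there is $m'>0$ such that $m'L_0 - \Delta$ is nef on $X_r$. Take $n \geq r(4m+4m')$, and let $\Gamma \subset X_n$ be an irreducible curve.

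Suppose $\Gamma \subset G_j$ with $j<r$. On each component of $G_j$ the divisor $-\Delta$ has bidegree $(a,a)$, so $-mL_0-\Delta$ is nef there. If $\Gamma \subset G_j$ with $j \geq r$, then $\Delta \cdot \Gamma = 0$ and Lemma \ref{lem.growth} applies. If $\Gamma$ lies in no $G_j$, then $\frac14\mcal{L}_n \cdot \Gamma \geq (m+m')L_0 \cdot \Gamma \geq (mL_0+\Delta) \cdot \Gamma$.
\end{proof}

\section{The Limit t-Structure} \label{sec.t}

Let $\msf{D}$ be the bounded derived category of coherent sheaves on $X$. Define
\[ s : \msf{D} \to \msf{D}, \qquad sF := (\mrm{R}q_* \mrm{L}p^* F) \otimes \OO(L) . \]
For a single Atiyah flop, pulling back to the blowup and pushing forward is an equivalence, by Bondal and Orlov \cite[Theorem 3.6]{BO}; see also \cite[Section 11.3]{Hu}. Base change holds for the fiber product of two blowups with disjoint centers. So $\mrm{R}q_*\mrm{L}p^*$ is a composition of such equivalences, and $s$ is an autoequivalence. For the same reason, if $n \geq r$ and $\mrm{pr} : X_n \to X_r$ is the projection to the first $r+1$ coordinates, then
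\begin{equation} \label{eqn.s}
s^{n-r}\, \mrm{R}\pi_{r*} N \cong \mrm{R}\pi_{n*} \bigl( \mrm{Lpr}^* N \otimes \OO(L_{r+1} + \cdots + L_n) \bigr)
\end{equation}
for any bounded coherent complex $N$ on $X_r$. Since $s\OO = \OO(L)$, Lemma \ref{lem.kod} gives
\begin{equation} \label{eqn.sO}
s^{n+1}\OO \cong \pi_{n*}\OO(\mcal{L}_n) \qquad (n \geq 0) .
\end{equation}
Thus $A \cong \bigoplus_{n \geq 0} \opn{Hom}(\OO,s^n\OO)$. The two products agree, as one sees at the generic point.

\begin{lem} \label{lem.stab}
Let $F \in \msf{D}$. For all $n \gg 0$ and every cohomology sheaf $E$ of $s^nF$, the complex $sE$ is a sheaf. Moreover $E$ has no associated points in $C_0$, and $sE$ has none in $C_{-1}$.
\end{lem}

\begin{proof}
For each of the finitely many nonzero cohomology sheaves $E'$ of $F$ choose an exact sequence
\[ 0 \to \mcal{V}'_1 \to \mcal{V}'_0 \to E' \to 0 , \]
where $\mcal{V}'_0$ is a sum of copies of $\OO(-mL)$. The sheaf $\mcal{V}'_1$ is torsion free, so it is locally free outside a closed set of dimension $\leq 1$. By condition (iv), for $n \gg 0$ this set is disjoint from $C_n$, and $E'$ is locally free at the generic points of $C_n$.

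The map $\pi_n \pi_0^{-1}$ identifies a neighborhood of $C_n$ with a neighborhood of $C_0$. By (\ref{eqn.s}) it identifies $s^nF$ with the twist of $F$ by $L_1 + \cdots + L_n$. By Lemma \ref{lem.growth}, the divisor $-mL_0 + L_1 + \cdots + L_n$ has nonnegative degree on each component of $\pi_0^{-1}(C_n)$ when $n \gg 0$. So near $C_0$ there is a locally free resolution
\[ 0 \to \mcal{V}_1 \to \mcal{V}_0 \to E \to 0 , \]
in which $\mcal{V}_0$ is a sum of line bundles of nonnegative degree on the components of $C_0$. In particular $E$ has no associated points in $C_0$.

The map $p^*\mcal{V}_1 \to p^*\mcal{V}_0$ is generically injective, hence injective. Therefore $\mrm{L}p^*E = p^*E$. The theorem on formal functions gives $\mrm{R}^1q_*p^*\mcal{V}_0 = 0$, since $p^*\mcal{V}_0(-kG)$ is a sum of line bundles of nonnegative degree on the fibers of $q$ for all $k \geq 0$. These fibers have dimension $\leq 1$, so $\mrm{R}^jq_*p^*E = 0$ for $j>0$. Thus $sE$ is a sheaf.

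Near $G$ the sheaf $p^*E$ has projective dimension $\leq 1$, so its associated points have codimension $\leq 1$. It is locally free at the generic points of $G$. Hence it has no nonzero local sections supported in $G$, and $sE$ has none supported in $C_{-1}$.
\end{proof}

The lemma shows that $s$ commutes with the standard truncations of $s^nF$ once $n$ is large. Consequently the subcategories
\[ \{ F \mid s^nF \in \msf{D}^{\leq 0} \text{ for all } n \gg 0 \}, \qquad
\{ F \mid s^nF \in \msf{D}^{\geq 0} \text{ for all } n \gg 0 \} \]
form a bounded t-structure on $\msf{D}$. The truncation of $F$ is $s^{-n}\tau^{\leq 0}s^nF$ for $n \gg 0$. The heart
\[ \msf{C} := \{ F \in \msf{D} \mid s^nF \text{ is a sheaf for all } n \gg 0 \} \]
is an abelian category. It is preserved by $s^{\pm 1}$, and it contains $\OO$ by (\ref{eqn.sO}). A short exact sequence in $\msf{C}$ becomes an exact sequence of sheaves after applying $s^n$ with $n \gg 0$.

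\begin{prop} \label{prop.noeth}
Every object of $\msf{C}$ is noetherian.
\end{prop}

\begin{proof}
For $F \in \msf{C}$ and $n \gg 0$ put
\[ \dim F := \dim \opn{Supp} s^nF, \qquad
\opn{len}_d F := \sum_x \opn{length} \HH^0_{\m_x}\bigl((s^nF)_x\bigr) , \]
where $x$ runs over the points of $X$ whose closure has dimension $d$. Only associated points contribute. Since $\sigma$ is an isomorphism from $X - C_0$ to $X - C_{-1}$, Lemma \ref{lem.stab} shows that these numbers do not depend on $n \gg 0$. The function $\opn{len}_d$ does not increase on passing to subobjects. On objects of dimension $\leq d$ it is additive, and it vanishes only on those of dimension $<d$.

We show by induction on $d$ that every chain $F_1 \subset F_2 \subset \cdots \subset F$ with $\dim F_i \leq d$ is stationary. For $d<0$ all the $F_i$ are zero. In general the numbers $\opn{len}_d F_i$ are bounded by $\opn{len}_d F$, so they are constant for $i \geq i_0$. The induction hypothesis then applies to the chain $F_i/F_{i_0} \subset F/F_{i_0}$.
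\end{proof}

\begin{prop} \label{prop.serre}
If $F \in \msf{C}$ then $\HH^j(X,s^nF) = 0$ for all $j>0$ and $n \gg 0$.
\end{prop}

\begin{proof}
Call an object of $\msf{D}$ {\em small} if it is supported on finitely many of the $C_i$. This property is preserved by $s^{\pm 1}$.

\medskip \noindent
Step 1. Suppose $F$ is small. After applying a power of $s$ we may assume that $F$ is a sheaf supported on $\bigcup_{i<0} C_i$. By d\'evissage we may assume it is a sheaf on a single reduced component. The functor $s^n$ moves this rational curve isomorphically and twists the sheaf by a line bundle of degree $\geq n$. So the assertion holds.

\medskip \noindent
Step 2. Given $m>0$, we find an object $E \in \msf{C}$ that satisfies the assertion, and a morphism $E \to \OO(-mL)$ in $\msf{D}$ with small cone. Take $r$ and $\Delta$ from Lemma \ref{lem.nef}, applied to $m+2$. For $n \geq r$ let $N_n := \OO(\mcal{L}_n - (m+1)L_0 - \Delta)$ on $X_n$, and put $E := s^{-r}\mrm{R}\pi_{r*}N_r$.

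By (\ref{eqn.s}) we have $s^nE \cong \mrm{R}\pi_{n*}N_n$. Since $L_0-K$ is nef, Lemma \ref{lem.kod} shows that for $n \gg 0$ this is a sheaf without higher cohomology. The inclusion $N_r \subset N_r(\Delta)$ gives a morphism $s^rE \to s^r\OO(-mL)$, which is an isomorphism outside $C_{-r} \cup \cdots \cup C_{-1}$.

\medskip \noindent
Step 3. We use descending induction on $j$, the case $j>3$ being trivial. Assume the assertion holds in degree $j+1$ for all objects. Then the objects that satisfy it in degree $j$ are closed under quotients and extensions in $\msf{C}$.

Let $F \in \msf{C}$. We may assume $F$ is a sheaf. Choose a surjection of sheaves $\OO(-mL)^k \to F$, and let $E^k \to F$ be its composition with the morphism of Step 2. For large $n$ the map $s^nE^k \to s^nF$ is surjective outside finitely many $C_i$. So the cokernel of $E^k \to F$ in $\msf{C}$ is small. Thus $F$ is an extension of a small object by a quotient of $E^k$, and Steps 1 and 2 finish the proof.
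\end{proof}

\begin{cor} \label{cor.ample}
Let $F, F' \in \msf{C}$.
\begin{enumerate}
\item For any $n_0$, the object $F$ is a quotient of a finite sum of objects $s^{-n}\OO$ with $n \geq n_0$.
\item $\opn{Ext}^j_{\msf{C}}(F,F') \cong \opn{Hom}_{\msf{D}}(F,F'[j])$ for all $j \geq 0$. These spaces are finite dimensional, and they vanish for $j>3$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) By Proposition \ref{prop.noeth} there is a largest subobject $F_1 \subset F$ that is a quotient of such a sum. Suppose $F/F_1 \neq 0$. For $k \gg 0$ the nonzero sheaf $s^k(F/F_1)$ has no associated points in any $C_i$ with $i \geq 0$, by Lemma \ref{lem.stab}. As $\mbb{C}$ is uncountable, its support contains a closed point $x \notin \bigcup_{i \geq 0} C_i$.

All the $s^n\OO_x$, $n \geq 0$, are skyscraper sheaves. So a surjection $s^k(F/F_1) \to \OO_x$ gives an epimorphism $F/F_1 \to S := s^{-k}\OO_x$ in $\msf{C}$. By Proposition \ref{prop.serre} the map $\HH^0(X,s^nF) \to \HH^0(X,s^nS) \neq 0$ is surjective for $n \gg 0$. This yields a morphism $s^{-n}\OO \to F$ that does not factor through $F_1$, a contradiction.

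\medskip \noindent
(2) By part (1) and Proposition \ref{prop.serre}, the $\delta$-functor $\opn{Hom}_{\msf{D}}(-,F'[j])$ on $\msf{C}$ is effaceable for $j>0$. Hence it coincides with $\opn{Ext}^j_{\msf{C}}(-,F')$. After applying a power of $s$, these spaces are $\opn{Ext}$ groups of sheaves on a smooth projective threefold.
\end{proof}

\section{The Rigid Dualizing Complex of a Wandering Flop}

\begin{thm} \label{thm.main}
Let $\sigma$ be a wandering flop and let $A = A(X,\sigma,L)$.
\begin{enumerate}
\item $A$ is a noetherian domain of finite Gelfand--Kirillov dimension, and it has a rigid dualizing complex $R_A$.
\item There is an exact sequence $0 \to M' \to M \to M'' \to 0$ as in Theorem \textup{\ref{thm0.1}}, and $R_A$ is not Auslander.
\item If $L$ is a sufficiently large multiple of an ample divisor, then $A$ is generated in degree $1$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) By Section \ref{sec.t}, Theorem \ref{thm.az} applies to $(\msf{C},\OO,s)$. So $A$ is right noetherian and satisfies $\chi$. By Corollary \ref{cor.ample}(2) the functors $\HH^j_{\m}$ with $j>4$ vanish on finite graded modules, and hence on all graded modules. The same holds for $A^{\mrm{op}} \cong A(X,\sigma^{-1},L)$. Now apply Theorem \ref{thm.vdb}.

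By condition (iii), $(\sigma^*-1)^3 = 0$ on numerical classes of divisors. So the divisor $\sum_{i=0}^n (\sigma^*)^iL$ has degree $O(n^3)$. Its space of sections contains $A_{n+1}$, and the order of vanishing of a nonzero section at a point is at most the degree. Hence $\dim A_n = O(n^9)$.

\medskip \noindent
(2) Let $C \times C'$ be a component of $G$, with $C \subset C_0$ and $C' \subset C_{-1}$. The complex $\mrm{L}p^*\OO_C$ has two cohomology sheaves \cite[Proposition 11.12]{Hu}. In degree $0$ it is $\OO_{C \times C'}$. In degree $-1$ it is the kernel of the surjection of conormal bundles $\OO(1,0)^2 \to \OO(1,1)$, namely $\OO(1,-1)$. Twisting and pushing forward by $q$ we get
\[ \mrm{R}q_*\mrm{L}p^*\OO_C(-1) \cong \OO_{C'}(-1)[1], \qquad
\mrm{R}q_*\mrm{L}p^*\OO_C(-2) \cong \OO_{C'}[-1] . \]
Therefore
\[ F' := \OO_{C'}(-1) \otimes \OO(L) \cong s\bigl(\OO_C(-1)[-1]\bigr), \qquad
F := \OO_{C'} \otimes \OO(L) \cong s\bigl(\OO_C(-2)[1]\bigr) . \]
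For a point $x \in C'$ there is an exact sequence $0 \to F' \to F \to \OO_x \to 0$ in $\msf{C}$.

For $n \geq 0$ both $s^nF'$ and $s^nF$ are line bundles of nonnegative degree on a rational curve, so they have only $\HH^0$. Applying $\Gamma_*$ gives an exact sequence $0 \to M' \to M \to M'' \to 0$ with $\dim M''_n = 1$ for all $n \geq 0$.

For $n<0$ we have
\[ s^nF' \cong \OO(-1-e_n)[-1], \qquad s^nF \cong \OO(-2-e_n)[1] \]
on a component of $C_{-n-1}$, where $e_{-1}=0$ and $e_n>0$ for $n<-1$. So $\HH^j(X,s^nF)$ is nonzero exactly when $j=0$, while $\HH^j(X,s^nF')$ is nonzero exactly when $j=2$ and $n<-1$. By Theorem \ref{thm.az}(3) and Corollary \ref{cor.ample}(2), the only nonzero local cohomology of $M$ is $\HH^1_{\m}$, and the only nonzero local cohomology of $M'$ is $\HH^3_{\m}$. Theorem \ref{thm.vdb} gives
\[ \opn{RHom}_A(M,R_A) \cong N[1], \qquad \opn{RHom}_A(M',R_A) \cong N'[3] \]
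for nonzero left modules $N$ and $N'$. The long exact sequence shows that $\opn{Ext}^{-2}_A(M'',R_A) \cong N'$, and that there is nothing in lower degrees. This gives the three canonical dimensions. By biduality $\opn{Ext}^{-3}_{A^{\mrm{op}}}(N',R_A) \cong M' \neq 0$. So the Auslander condition fails for $M''$.

\medskip \noindent
(3) Let $L'$ be ample. Resolve the ideal sheaf $\mcal{I}$ of $X_1 \subset X \times X$ by sums of sheaves $\OO(-k_jL') \boxtimes \OO(-k_jL')$, placed in degrees $-j \leq 0$. Take a multiple $L$ of $L'$ such that $\frac14L - K_X - k_jL'$ is nef for $j \leq 5$. By Lemma \ref{lem.kod}, the sheaves $s^n\OO \otimes \OO(-k_jL')$ have no higher cohomology for $n \geq 1$ and $j \leq 5$. Since $\dim(X \times X) = 6$, the complex $(s^n\OO \boxtimes s\OO) \otimes^{\mrm{L}} \mcal{I}$ has no first hypercohomology. Hence $A_n \otimes A_1 \to A_{n+1}$ is surjective.
\end{proof}

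\begin{rem}
The complex $\opn{RHom}_A(M'',R_A)$ is a perverse module in the sense of \cite{YZ2}, yet its cohomology in degree $-2$ has canonical dimension $3$. So the description of the rigid perverse t-structure by support conditions in \cite[Theorem 0.3]{YZ2} does not extend to all algebras with a rigid dualizing complex.
\end{rem}

\begin{thm} \label{thm.strong}
Let $B$ be any algebra that has $A = A(X,\sigma,L)$ as a quotient. Then $B$ is not strongly noetherian, and $B \otimes B$ is not noetherian.
\end{thm}

\begin{proof}
It is enough to treat $B=A$. Let $U \subset X$ be a nonempty affine open set, and let $N_n \subset \Gamma(U,s^n\OO)$ be the $\OO(U)$-submodule generated by $A_n$. Then $\bigoplus_n N_n$ is a cyclic left $(\OO(U) \otimes A)$-module. If $A$ were strongly noetherian, this module would be flat over a dense open set $U' \subset U$, by the generic flatness theorem \cite[Theorem 0.1]{ASZ}. Each $N_{n+1}$ would then be invertible on $U'$. Its pullback by $\pi_n$ surjects onto the ample sheaf $\OO(\mcal{L}_n)$, so $\pi_n$ would have finite fibers over $U'$ for every $n$. Then $U'$ would miss all the $C_i$ with $i<0$, which is impossible.

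Next consider $S := \bigoplus_n A_n \otimes A_n$. It is the degree zero part of a $\mbb{Z}$-grading of $A \otimes A$, so it suffices to show that $S$ is not noetherian. Let $J \subset S$ be the ideal such that $J_{n+1}$ consists of the sections on $X_n \times X_n$ that vanish on the diagonal. Since $\mcal{L}_n$ is very ample, the elements $a \otimes b - b \otimes a \in J_{n+1}$ have no other common zeros. If $J$ were generated as a right ideal in degrees $\leq n$, then $J_{n+1}$ would vanish at every pair of points with the same image in $X_{n-1}$. But $X_n \to X_{n-1}$ is not injective.
\end{proof}

\section{A Gorenstein Domain} \label{sec.gor}

In this section we assume in addition:
\begin{equation} \label{eqn.G}
\begin{gathered}
\HH^j(X,\OO) = 0 \text{ for } j>0, \text{ and there is an effective} \\
\text{anticanonical divisor } Z \text{ with } p^*Z = q^*Z .
\end{gathered}
\end{equation}
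The projection formula gives natural isomorphisms $s(F(-Z)) \cong (sF)(-Z)$, compatible with the maps to $sF$. The divisor $\pi_i^*Z$ does not depend on $i$. The sections vanishing on it form a graded ideal $I \subset A$, with $I_n = \HH^0(X,(s^n\OO)(-Z))$.

\begin{prop} \label{prop.omega}
We have $R_A \cong \omega[4]$ for a graded bimodule $\omega$. There are a scalar $c \neq 0$ and an isomorphism of right modules $\psi : I \to \omega$ such that $a\,\psi(x) = c^m \psi(ax)$ for all $a \in A_m$ and $x \in I$.
\end{prop}

\begin{proof}
For $n \geq 0$ the sheaf $s^n\OO$ has only $\HH^0$, by Lemma \ref{lem.kod} and (\ref{eqn.G}). For $n>0$ Serre duality gives
\[ \HH^j(X,s^{-n}\OO) = \opn{Hom}(s^n\OO,\OO[j]) \cong \HH^{3-j}(X_{n-1},\OO(\mcal{L}_{n-1}+K))^* . \]
This is zero for $j \neq 3$, by Lemma \ref{lem.kod}. So the only nonzero local cohomology of $A$ is
\[ E := \HH^4_{\m}(A) = \bigoplus_n \opn{Hom}(\OO,s^n\OO[3]) , \]
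and $\omega = E^*$. Both actions of $A$ on $E$ are given by composition, as in Theorem \ref{thm.az}(1).

For $x \in I_n$ and $\xi \in E_{-n}$ define
\[ x\xi := s^{-n}(x)[3] \circ \xi, \qquad \xi x := s^n(\xi)(-Z) \circ x . \]
Both lie in the one dimensional space $\HH^3(X,\OO(-Z))$, which we identify with $\mbb{C}$. These products are associative with the actions of $A$.

By Serre duality the pairing $\xi x$ is perfect. By the symmetry of the Serre trace, $\xi x$ is also the trace of $s^n(x\xi) \in \opn{Hom}(s^n\OO,(s^n\OO)(-Z)[3])$. The trace is bijective on this space, because $\opn{End}(s^n\OO) = \mbb{C}$. Hence $x\xi = c_n\, \xi x$, where the scalar $c_n \neq 0$ depends only on $n$.

Put $\psi(x)(\xi) := x\xi$. This is an isomorphism of right modules. For $a \in A_m$, $x \in I_n$ and $\xi \in E_{-n-m}$ we have
\[ (a\psi(x))(\xi) = x\xi a = c_n\, \xi a x = c_nc_{n+m}^{-1}\, \psi(ax)(\xi) . \]
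Multiplying $x$ on the right by a nonzero element of $A_1$ shows that the ratio $c := c_n/c_{n+1}$ is the same for all $n$ with $I_n \neq 0$.
\end{proof}

Consider the skew polynomial ring $\bigoplus_{j \geq 0} z^jA$, in which $\deg z = 1$ and $az = c^m za$ for $a \in A_m$. Define its subring
\[ B := \bigoplus_{j \geq 0} \bigl( z^{2j}A \oplus z^{2j+1}I \bigr) . \]

\begin{thm} \label{thm.gor}
The algebra $B$ is a noetherian connected graded domain of finite Gelfand--Kirillov dimension, and $A$ is a quotient of it. It is AS-Gorenstein of dimension $5$, and it is not Auslander--Gorenstein.
\end{thm}

\begin{proof}
Clearly $B$ is a domain with polynomially bounded Hilbert function, and $g := z^2$ is a normal element. By Proposition \ref{prop.omega}, the quotient $\bar{B} := B/gB = A \oplus zI$ is the trivial extension of $A$ by $\omega$, up to a degree shift which we suppress. It is finite over $A$ on both sides, so it is noetherian. Hence so is $B$ \cite[Lemma 8.2]{ATV}.

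The rest of the argument applies on either side. Since $\opn{RHom}_A(\omega,\omega) \cong A$, the projection $\bar{B} \to \omega$ induces an isomorphism of $\bar{B}$-modules $\bar{B} \cong \opn{RHom}_A(\bar{B},\omega)$; cf.\ \cite{Jo}. Also $\opn{RHom}_B(\bar{B},B) \cong \bar{B}[-1]$. By adjunction and Theorem \ref{thm.vdb}, every finite graded $\bar{B}$-module $N$ satisfies
\begin{equation} \label{eqn.ext}
\opn{Ext}^j_B(N,B) \cong \opn{Ext}^{j-1}_{\bar{B}}(N,\bar{B}) \cong \opn{Ext}^{j-1}_A(N,\omega) \cong \HH^{5-j}_{\m}(N)^*
\end{equation}
as vector spaces. This vanishes for $j>5$. For $N=\mbb{C}$ it is one dimensional when $j=5$ and zero otherwise.

If $N$ is a finite graded $B$-module without $g$-torsion and $j \geq 5$, then the vanishing of $\opn{Ext}^{j+1}_B(N/Ng,B)$ and the graded Nakayama lemma give $\opn{Ext}^j_B(N,B) = 0$. The $g$-torsion submodule of a finite module is filtered by $\bar{B}$-modules. So $B$ is AS-Gorenstein of dimension $5$.

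Finally view the modules $M' \subset M$ of Theorem \ref{thm.main} as $B$-modules. By (\ref{eqn.ext}) their canonical dimensions with respect to the dualizing complex $B$ are $-2$ and $-4$. This cannot happen over an Auslander--Gorenstein ring.
\end{proof}

The same proof shows that $\bar{B}$ is AS-Gorenstein of dimension $4$ and is not Auslander--Gorenstein.

\section{The Cremona Action} \label{sec.crem}

It remains to construct a wandering flop. In this section we recall the family of surfaces involved, in the form we need.

Let $\Lambda$ be the lattice with orthogonal basis $h,e_1,\ldots,e_9$, where $h^2=1$ and $e_i^2=-1$. Put $\delta := 3h - \sum e_i$ and $Q := \delta^{\perp}$. Then $Q/\mbb{Z}\delta$ is the negative definite lattice $E_8$. A {\em root} is an element $b \in Q$ with $b^2=-2$, and its reflection is $\rho_b(x) := x + (x \cdot b)b$.

The roots are the real roots of the affine root system $E_8^{(1)}$, with simple roots $a_0 := h-e_1-e_2-e_3$ and $a_i := e_i-e_{i+1}$ for $1 \leq i \leq 8$. The Weyl group $W$ acts transitively on them. The coefficient of $a_0$ in $b$ is $h \cdot b$, so $b$ is positive if $h \cdot b>0$ and negative if $h \cdot b<0$. An {\em inversion} of $w \in W$ is a positive root $b$ such that $wb$ is negative. Put $\alpha := a_8$ and $t := \rho_\alpha\rho_{\delta-\alpha}$. Then for all $k \in \mbb{Z}$
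\begin{equation} \label{eqn.t}
t^k(x) = x + k(x \cdot \delta)\alpha + \bigl( k^2 (x \cdot \delta) - k (x \cdot \alpha) \bigr)\delta .
\end{equation}

Identify $(u_1,\ldots,u_9) \in \mbb{C}^9$ with the homomorphism $\phi : Q \to \mbb{C}$ given by $\phi(dh+\sum m_ie_i) := \sum m_iu_i$. Let $P \cong \mbb{P}^8$ be the space of nonzero $\phi$ up to scalars. The group $W$ acts on it by $w\phi := \phi \circ w^{-1}$. For a root $b$ let $P_b$ be the hyperplane $\{\phi(b)=0\}$.

The smooth points of the cubic $yz^2=x^3$ are the points $(u:u^3:1)$, and three of them are collinear when their parameters $u$ add up to zero. Let $\mbb{C}^\times$ act with weights $1,3,0$ on $x,y,z$ and with weight $1$ on each $u_i$. The quotient of $\mbb{P}^2 \times (\mbb{C}^9-0)$ is a $\mbb{P}^2$-bundle $\mcal{Y}_0 \to P$. It contains a family of cuspidal cubics with nine sections $u=u_i$.

Blow up these sections in order, each time on the strict transform of the cubics. We get smooth projective families $\mcal{Y}_1,\ldots,\mcal{Y}_9 =: \mcal{Y}$ over $P$, defined over $\mbb{Q}$. Let $\mcal{D} \subset \mcal{Y}$ be the strict transform of the cubics, and let $\mcal{H}$ be the pullback of a hyperplane of $P$. Each fiber $Y_\phi$ has Picard group $\Lambda$. The cubic $D_\phi \subset Y_\phi$ is anticanonical of class $\delta$, and the restriction map $Q \to \opn{Pic}^0 D_\phi \cong \mbb{C}$ is $\phi$.

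Let $\tilde{h}$ be the pullback of the divisor $\{y=0\}$, and let $\tilde{e}_i$ be the total transform of the $i$th exceptional divisor. Extend this linearly to a map $x \mapsto \tilde{x}$ from $\Lambda$ to $\opn{Pic}\mcal{Y}$. Then $\opn{Pic}\mcal{Y} = \tilde{\Lambda} \oplus \mbb{Z}\mcal{H}$, and $\tilde{\Lambda}$ consists of the classes that are trivial on the section formed by the cusps. The function $u_1^6(yz^2-x^3)/y^3$ is $\mbb{C}^\times$-invariant. So is the relative form $u_1^{-1}(y-x^3)^{-1}\mrm{d}x \wedge \mrm{d}y$ on the chart $z=1$. Taking their divisors we get
\begin{equation} \label{eqn.classes}
\tilde{\delta} = \mcal{D} + 6\mcal{H}, \qquad K_{\mcal{Y}/P} = -\mcal{D} - \mcal{H} .
\end{equation}

\begin{lem} \label{lem.nodal}
Suppose $\phi(\delta) \neq 0$, and let $\Sigma_\phi$ be the finite root system of roots killed by $\phi$, with the induced notion of positivity. Every simple root of $\Sigma_\phi$ is the class of a smooth rational curve in $Y_\phi$ disjoint from $D_\phi$.
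\end{lem}

\begin{proof}
We first show that every positive $b \in \Sigma_\phi$ is effective. If $h \cdot b = 0$ then $b=e_i-e_j$ with $i<j$ and $u_i=u_j$, and this is clear. If $h \cdot b>0$, then $\HH^2(\OO(b)) = \HH^2(\OO(b-\delta)) = 0$ by Serre duality. So $\HH^1(\OO(b))$ surjects onto $\HH^1(\OO_{D_\phi}) = \mbb{C}$. The Euler characteristic of $\OO(b)$ is zero, so $b$ is effective.

Write an effective divisor of class $b$ as $kD_\phi+E$, where $E$ does not contain $D_\phi$. Since $E \cdot D_\phi = 0$, the components of $E$ are disjoint from $D_\phi$. Their classes therefore lie in the negative definite lattice $\opn{Ker}\phi$. Hence $k\phi(\delta)=0$, so $k=0$. By adjunction the components are smooth rational curves whose classes are roots in $\Sigma_\phi$. These roots are positive, because a root and its negative cannot both be effective. If $b$ is simple there is only one component, with multiplicity one.
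\end{proof}

We call these curves {\em nodal}. For a positive root $b$, let $\mcal{N}_b \subset \mcal{Y}$ be the closure of the nodal curve over the generic point of $P_b$. If $\phi(\delta) \neq 0$ and $b$ is simple in $\Sigma_\phi$, then the fiber of $\mcal{N}_b$ over $\phi$ is the nodal curve of class $b$. Indeed $h^0(\OO(b))=1$ on the fibers near $\phi$ in $P_b$, so the effective divisors of class $b$ form a flat family there.

\begin{prop} \label{prop.crem}
For each $a \in \{a_0,\ldots,a_8\}$ there is a birational self-map $r_a$ of $\mcal{Y}$, lying over $\rho_a$, with the following properties.
\begin{enumerate}
\item Over $P-P_a$ it is an isomorphism, and it induces $\rho_a$ on the Picard groups of the fibers. It is also an isomorphism near $\mcal{D}$, and it preserves $\mcal{D}$.
\item $\mcal{N}_a$ is a $\mbb{P}^1$-bundle over $P_a$, and $r_a$ is the family of Atiyah flops of its fibers. Over any line not contained in $P_a$ it restricts to one Atiyah flop.
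\item Write $r_a = q_a \circ p_a^{-1}$, where $p_a$ is the blowup of $\mcal{N}_a$, with exceptional divisor $\mcal{G}_a$. Then $q_a^*\widetilde{\rho_ax} = p_a^*\tilde{x} + (x \cdot a)\,\mcal{G}_a$ for all $x \in \Lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider a smooth family of surfaces containing the family of cubics, and two sections of the smooth locus of the cubics whose parameters differ by $\phi(a)$. Near their intersection they have ideals $(v,\xi)$ and $(v,\xi')$. Here $v=0$ defines the cubics, $\xi-\xi'$ is a local equation of $P_a$, and $v,\xi,\xi'$ are part of a coordinate system. The blowup of the ideal $(v,\xi\xi')$ has a family of ordinary double points $vv'=\xi\xi'$, away from the strict transform of the cubics. Its two small resolutions are the successive blowups of the two sections in the two possible orders. So reversing the order is a family of Atiyah flops. Later blowups on the cubics do not affect it.

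For $a=a_i$ with $i \geq 1$ apply this to the sections $u_i$ and $u_{i+1}$ of $\mcal{Y}_{i-1}$.

For $a=a_0$, note that in every fiber of $\mcal{Y}_2$ the class $h-e_1-e_2$ is a $(-1)$-curve, meeting the cubic at $-u_1-u_2$. Contract these curves to get a family $\mcal{Z}$ with fibers $\mbb{F}_0$ or $\mbb{F}_2$. Then $\mcal{Y}_3$ is obtained from $\mcal{Z}$ by blowing up the sections $-u_1-u_2$ and $u_3$, which differ by $\phi(a_0)$. Reverse their order. The cubic misses the $(-2)$-curve of $\mbb{F}_2$. So in the blowup of $\mcal{Z}$ at $u_3$ we can contract first $h-e_1-e_3$ and then $h-e_2-e_3$. The result is a $\mbb{P}^2$-bundle containing the same cubics, in which three points are collinear when their parameters add up to $\phi(a_0)$. Translating the parameter by $-\phi(a_0)/3$ identifies this bundle with $\mcal{Y}_0$, and the nine sections with those that belong to $\phi \circ \rho_a$.

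This proves (1) and (2). The two sides of (3) agree on the general fiber and on the section of cusps, so they differ by a multiple of $\mcal{G}_a$. Both have degree zero on the curves contracted by $q_a$, so they are equal.
\end{proof}

For $w \in W$ choose a reduced word, and let $r_w$ be the corresponding composition of the maps $r_a$. The letters of the word correspond bijectively to the inversions $b$ of $w$, and the flop belonging to $b$ takes place over the transform of $P_b$. So $r_w$ is an isomorphism away from these hyperplanes. If $b$ is a positive root that is not an inversion, then $r_w$ maps $\mcal{N}_b$ birationally onto $\mcal{N}_{wb}$.

\begin{lem} \label{lem.class}
Let $f : \Gamma \to \mcal{Y}$ be a morphism from a smooth projective curve, of degree $d$ over a line $T \subset P$. Define $[f] \in \Lambda$ by $[f] \cdot x = \deg f^*\tilde{x}$. If $T \not\subset P_b$ for all inversions $b$ of $w$, then
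\[ [r_w \circ f] = w \Bigl( [f] + \sum\nolimits_b \mu_b\, b \Bigr), \qquad 0 \leq \mu_b \leq d , \]
where $b$ runs over the inversions. We have $\mu_b=0$ if, at the step belonging to $b$, the transform of $f$ misses the flopping locus.
\end{lem}

\begin{proof}
For $w=\rho_a$ lift $f$ to the blowup, and let $\mu_a$ be the degree of $\mcal{G}_a$ on the lift. The formula is Proposition \ref{prop.crem}(3). Since $\mcal{G}_a$ is a component of the pullback of $P_a$, we have $0 \leq \mu_a \leq d$. The general case follows by induction on the length of $w$.
\end{proof}

\section{The Theorem on the Nodal Curves}

\begin{thm} \label{thm.nodal}
Let $V \subset \mcal{Y}$ be an irreducible closed subvariety of dimension $8$ that dominates $P$. There are only finitely many positive roots $b$ such that $V \cap \mcal{N}_b$ surjects onto $P_b$.
\end{thm}

The idea is as follows. A horizontal curve of bounded degree inside $\mcal{N}_\gamma$, for a large root $\gamma$, has to meet many other families $\mcal{N}_b$. This comes from Lemma \ref{lem.class}. But nodal curves with orthogonal classes are disjoint, and together with the next lemma this limits how many of the families can be met.

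\begin{lem} \label{lem.indep}
Let $V$ be an irreducible variety and let $(x,y,z) : V \to \mbb{A}^3$ be dominant. There is a nonzero polynomial $g$ with the following property. If $g(x_0,y_0,z_0) \neq 0$ and $V'$ is an irreducible component of $\{x=x_0\}$, then every irreducible component of $V' \cap \{y=y_0\}$ meets every irreducible component of $V' \cap \{z=z_0\}$.
\end{lem}

\begin{proof}
After a generically finite base change and shrinking, the irreducible components of a geometric generic fiber spread out to those of all the fibers \cite[Section 9.7]{EGA}. Nonempty intersections stay nonempty. So it is enough to consider elements $x_0,y_0,z_0$ of an algebraically closed field $\Omega$ that are algebraically independent over $\mbb{C}$.

Then $V'$ is defined over $k := \overline{\mbb{C}(x_0)}$, and $(y,z) : V' \to \mbb{A}^2_k$ is dominant. So some component of $V' \cap \{y=y_0\}$ meets some component of $V' \cap \{z=z_0\}$. The components of the first kind are permuted transitively by the Galois group of $\overline{k(y_0)}$ over $k(y_0)$, and likewise for the second kind. The fields $\overline{k(y_0)}$ and $\overline{k(z_0)}$ are linearly disjoint over $k$. Hence any pair of such automorphisms extends to $\Omega$. So all pairs of components are conjugate, and every pair meets.
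\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm.nodal}}]
Step 1. Suppose there are infinitely many such roots. The roots fall into finitely many classes modulo $2\delta$, and $W$ is transitive on roots. After replacing $V$ by its strict transform under a suitable $r_w$, we may therefore assume that $V \cap \mcal{N}_\gamma$ surjects onto $P_\gamma$ for infinitely many roots
\[ \gamma = \alpha + 2m\delta, \qquad m>0 . \]
From now on $m$ is one of these integers and is large. All constants are independent of $m$.

We normalize $\phi(\delta)=1$ on the affine space $\{\phi(\delta) \neq 0\} \subset P$. Let $U$ be the complement of a hypersurface in this affine space, chosen so that $V^\circ := V|_U$ is finite \'etale over $U$. For large $m$ the hyperplane $P_\gamma$ meets $U$, and some connected component $V_\gamma$ of $V^\circ|_{P_\gamma}$ lies in $\mcal{N}_\gamma$.

\medskip \noindent
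Step 2. Call a positive root $b$ {\em relevant} if $b \cdot \alpha = -1$ and $h \cdot b<3m$. Call it {\em active} if moreover some connected component of $V_\gamma|_{P_b}$ lies in $\mcal{N}_b$. Fix representatives $\beta$ of the finitely many classes modulo $\delta$ of roots with $\beta \cdot \alpha = -1$.

If $\beta \cdot \beta' = 0$, then $\alpha,\beta,\beta'$ are linearly independent modulo $\delta$. So Lemma \ref{lem.indep} applies to the functions $\phi(\alpha),\phi(\beta),\phi(\beta')$ on $V^\circ$. Let $c$ bound the degrees of the resulting polynomials $g$. Call a class {\em crowded} if it contains more than $c$ active roots. We claim that two crowded classes are never orthogonal.

Suppose $\beta$ and $\beta'$ are crowded and orthogonal. For large $m$ the polynomial $g(-2m,y,z)$ is nonzero. So there are active roots $b=\beta+j\delta$ and $b'=\beta'+j'\delta$ with $g(-2m,-j,-j') \neq 0$. By the lemma, a component of $V_\gamma|_{P_b}$ lying in $\mcal{N}_b$ meets a component of $V_\gamma|_{P_{b'}}$ lying in $\mcal{N}_{b'}$. Their intersection is finite \'etale over $U \cap P_\gamma \cap P_b \cap P_{b'}$, so it surjects onto this set. Hence $\mcal{N}_b$ and $\mcal{N}_{b'}$ meet over a very general point $\phi$ of $P_\gamma \cap P_b \cap P_{b'}$.

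At such a point $\Sigma_\phi$ has rank $3$. It contains the roots $b$, $\gamma-b-b'$ and $b'$, which form a base of type $A_3$. All three are positive, since $h \cdot \gamma = 6m$. So they are the simple roots of $\Sigma_\phi$. By Lemma \ref{lem.nodal}, the fibers of $\mcal{N}_b$ and $\mcal{N}_{b'}$ over $\phi$ are distinct irreducible curves with intersection number $b \cdot b' = 0$. They are therefore disjoint. This contradiction proves the claim.

It follows that {\em there are at most seven crowded classes}. Indeed, the product of two distinct crowded classes is $\pm 1$. If $\beta \cdot \beta' = 1$, then $\beta+\beta' \equiv \alpha$ modulo $\delta$. Any third class then has products $0$ and $-1$ with these two, in some order, so it is not crowded. Otherwise the crowded classes and $\alpha$ have pairwise products $-1$. Their Gram matrix is then nonsingular, and $Q/\mbb{Z}\delta$ has rank $8$.

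\medskip \noindent
Step 3. Choose a very general line $T \subset P_\gamma$. Let $f : \Gamma \to \mcal{Y}$ be the normalization of the closure of a component of $V_\gamma|_T$, and let $d \geq 1$ be its degree over $T$. The curve $f(\Gamma)$ is an irreducible component of $V|_T$. By B\'ezout's theorem its degree in a fixed projective embedding of $\mcal{Y}$ is bounded. So $d$ and $[f]$ are bounded. Since $f(\Gamma) \not\subset \mcal{D}$, formula (\ref{eqn.classes}) gives $[f] \cdot \delta \geq 6d$.

Let $w := t^{-m}$. By (\ref{eqn.t}) we have
\[ wb = b + m(b \cdot \alpha)\delta \ \text{ for } b \in Q, \qquad w\gamma = \alpha, \qquad w^{-1}h = h + 3m\alpha + 3m^2\delta . \]
In particular $\gamma$ is not an inversion of $w$. So Lemma \ref{lem.class} applies, and $r_w \circ f$ maps $\Gamma$ into $\mcal{N}_\alpha$. The variety $\mcal{N}_\alpha$ lies over the eighth section of $\mcal{Y}_0$, where $y=u_8^3$. Hence $[r_w \circ f] \cdot h = 3d$. Now Lemma \ref{lem.class} gives
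\begin{equation} \label{eqn.lower}
\sum\nolimits_b \mu_b\, (-h \cdot wb) = [f] \cdot w^{-1}h - 3d \geq 18\,d\,m^2 - O(m) .
\end{equation}

\medskip \noindent
Step 4. We bound the same sum from above. An inversion $b$ satisfies $h \cdot b \geq 0$ and $b \cdot \alpha \in \{-1,-2\}$. Its {\em weight} is the number
\[ -h \cdot wb = -3m(b \cdot \alpha) - h \cdot b \geq 0 . \]
The inversions with $b \cdot \alpha = -2$ are the roots $\alpha+j\delta$ with $0 \leq j<2m$. Their total weight is $6m^2+O(m)$. The other inversions of positive weight are the relevant roots. Each has weight at most $3m$, and their total weight in one class modulo $\delta$ is $\frac32m^2+O(m)$.

Suppose $b$ is relevant but not active, and $P_b \cap P_\gamma$ meets $U$. We claim that $\mu_b=0$. The point $\phi = T \cap P_b$ is very general in $P_\gamma \cap P_b$. So the positive roots in $\Sigma_\phi$ are $b$, $\gamma-b$ and $\gamma$. Only $b$ is an inversion, because $w(\gamma-b) = \alpha-wb$ is positive. The steps of $r_w$ that precede the one belonging to $b$ are therefore isomorphisms over a neighborhood of $\phi$, and they carry $\mcal{N}_b$ to the flopping locus. As $b$ is not active, $V_\gamma \cap \mcal{N}_b$ does not dominate $P_\gamma \cap P_b$, so it has no point over $\phi$. Since $\phi \in U$, the points of $f(\Gamma)$ over $\phi$ lie in $V_\gamma$. Hence $\mu_b=0$.

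For $b$ in a fixed class, the sets $P_b \cap P_\gamma$ are distinct parallel hyperplanes in the affine part of $P_\gamma$. Only a bounded number of them can miss $U$. So a class that is not crowded contributes $O(m)$ to the sum. Using $\mu_b \leq d$ and Step 2 we get
\[ \sum\nolimits_b \mu_b\, (-h \cdot wb) \leq \bigl( 6 + 7 \cdot \tfrac32 \bigr) d\,m^2 + O(m) = \tfrac{33}{2}\,d\,m^2 + O(m) . \]
For large $m$ this contradicts (\ref{eqn.lower}).
\end{proof}

\section{Existence of Wandering Flops}

Let $\phi_\infty \in P$ be the point $x \mapsto x \cdot \alpha$. The lines through it form a projective space of dimension $7$. Choose such a line $\ell$ that is generic over $\overline{\mbb{Q}}$. It is defined over an algebraically closed field $k \subset \mbb{C}$ of transcendence degree $7$. Its points other than $\phi_\infty$ are
\[ \phi_\lambda = \phi_0 + \lambda\phi_\infty \quad (\lambda \in \mbb{C}), \qquad \text{where } \phi_0(\delta)=1 . \]
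By (\ref{eqn.t}) we have $t\phi_\lambda = \phi_{\lambda+1}$ and $t\phi_\infty = \phi_\infty$. Define $X := \mcal{Y}|_\ell$. This is a smooth projective rational threefold.

\begin{thm} \label{thm.exist}
The map $r_t$ restricts to a wandering flop $\sigma$ of $X$, and condition \textup{(\ref{eqn.G})} holds.
\end{thm}

\begin{proof}
Let $b$ be a root with $b \cdot \alpha \neq 0$. Then $\phi_\infty \notin P_b$, so $\ell \cap P_b$ is a single point, generic in $P_b$ over $\overline{\mbb{Q}}$. The only roots that vanish there are $\pm b$. Let $N_b = N_{-b} \subset X$ be the nodal curve in the fiber over this point.

If $b$ is an inversion of $t$, then $b \cdot \alpha>0$, and $t^{-i}b = b + i(b \cdot \alpha)\delta$ is positive exactly when $i \geq 0$. So, as $b$ runs over the inversions and $i$ over $\mbb{Z}$, the roots $t^{-i}b$ are distinct even up to sign. Put
\[ C_i := \bigcup\nolimits_b N_{t^{-i}b} . \]
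All these curves lie in distinct fibers. Conditions (i) and (ii) of Definition \ref{dfn.wf} now follow from Proposition \ref{prop.crem}.

Let $D := \mcal{D}|_\ell$, and let $Y_\infty$ be the fiber over $\phi_\infty$. Both are preserved by $\sigma$ and are disjoint from all the $C_i$. So each has the same pullback under $p$ and $q$. The group $\opn{Pic}X$ is generated by $Y_\infty$ and the classes $\tilde{x}$, and $\sigma_*\tilde{x} = \widetilde{tx}$ by Proposition \ref{prop.crem}(3). By (\ref{eqn.t}) and (\ref{eqn.classes}),
\[ \sigma^*\tilde{x} - 2\tilde{x} + \sigma_*\tilde{x} = 2(x \cdot \delta)\,(D+6Y_\infty) . \]
This proves (iii). By (\ref{eqn.classes}) the divisor $Z := D+3Y_\infty$ is anticanonical. As $X$ is rational, (\ref{eqn.G}) holds.

To prove (iv), suppose some curve meets $N_b$ for all $b$ in an infinite set of positive roots. Consider the effective $1$-cycles of the same degree that meet all these $N_b$. They form a nonempty closed subset of the Chow variety of $X$, defined over $k$, so there is one defined over $k$. Some irreducible component $\Gamma$ of it meets infinitely many $N_b$, and therefore dominates $\ell$.

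Let $V \subset \mcal{Y}$ be the smallest closed subset defined over $\overline{\mbb{Q}}$ that contains $\Gamma$. It is irreducible, it has dimension at most $7+1$, and it dominates $P$. Whenever $\Gamma$ meets $N_b$, the image of $V \cap \mcal{N}_b$ in $P_b$ is a closed set defined over $\overline{\mbb{Q}}$ that contains the generic point $\ell \cap P_b$. So this image is all of $P_b$. This contradicts Theorem \ref{thm.nodal}.
\end{proof}

\begin{que} \label{que}
Is there a noetherian AS-regular algebra that is not Auslander regular? In particular, is the algebra of some wandering flop a graded quotient of a noetherian AS-regular algebra?
\end{que}

\end{document}
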